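\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,enumerate,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{notation*}{Notation}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newcommand{\F}{\mathbb{F}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Dh}{\widehat{\mathbb{D}}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Cen}{\mathcal{C}}
\newcommand{\eps}{\epsilon}
\newcommand{\ns}[1]{{}^*\!#1}
\newcommand{\defn}[1]{{\bf #1}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\trd}{trd}
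\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\lc}{lc}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\ev}{ev}

\begin{document}

\title{Elekes-Szabó over function fields and Drinfeld modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine exactly which varieties over a finitely generated field of positive characteristic admit no Elekes-Szabó powersaving on points of bounded degree. Besides the examples familiar from characteristic 0, there is just one further source: Drinfeld modules. Over the perfect closure the answer is different, and there we prove the full analogue of the Bays-Breuillard classification, in all dimensions.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $K$ is an infinite field of characteristic $p>0$ with algebraic closure $k$, and $K_r$ is the set of elements of $k$ of degree at most $r$ over $K$. Let $k\{\tau\}$ be the ring of additive polynomials under composition, where $\tau(x)=x^p$. Any $\phi\in k\{\tau\}\setminus k$ defines a \defn{Drinfeld module}, with endomorphism ring $\End(\phi):=\{f\in k\{\tau\}: f\phi=\phi f\}$. Our main result is the following classification.

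\begin{theorem}\label{t:main}
Let $K$ be finitely generated, and let $V\subseteq\mathbb{A}^n$ be an irreducible variety over $k$. Then exactly one of the following holds.
\begin{enumerate}[(i)]
\item For each $r$ there are $C,\eps>0$ such that for all $N\geq1$ and all $X_1,\ldots,X_n\subseteq K_r$ of size at most $N$,
$$|V\cap(X_1\times\cdots\times X_n)|\leq CN^{\dim V-\eps}.$$
\item $V$ is in co-ordinatewise correspondence with a product of groups of the form $\{Bx:x\in G^m\}\leq G^l$ with $B\in\Mat_{l\times m}(R)$, where in each factor $(G,R)$ is one of
$$(\Gm,\mathbb{Z}),\qquad (E,\End(E)),\qquad(\Ga,k),\qquad(\Ga,\End(\phi)),$$
for an elliptic curve $E$ or a Drinfeld module $\phi$ over $k$.
\end{enumerate}
\end{theorem}

The proof also decides which additive polynomials in several variables are expanders. Let $\D$ be the division ring of fractions of $k\{\tau\}$, and let $\End^0(\phi)\subseteq\D$ be that of $\End(\phi)$.

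\begin{corollary}\label{c:sumprod}
Let $K$ be finitely generated, let $l\geq2$, and let $f_1,\ldots,f_l\in k\{\tau\}$ be non-zero. Then exactly one of the following holds.
\begin{enumerate}[(i)]
\item For each $r$ there are $c,\eps>0$ such that $|f_1(A)+\cdots+f_l(A)|\geq c|A|^{1+\eps}$ for all finite $A\subseteq K_r$.
\item The elements $f_1^{-1}f_j$ can be simultaneously conjugated in $\D$ into $k$, or into $\End^0(\phi)$ for some Drinfeld module $\phi$.
\end{enumerate}
\end{corollary}

For instance, $|A+\theta A+\tau(A)|\geq c|A|^{1+\eps}$ for finite $A\subseteq\F_p(\theta)$. This bound fails over the perfect closure of $\F_p(\theta)$. For such fields we obtain a classification in which the co-ordinates may have any dimension; the terms are defined in Section~\ref{s:prelim}.

\begin{theorem}\label{t:perfect}
Suppose $K$ is perfect and admits a valuation with finite residue field. Let $W_1,\ldots,W_n$ be irreducible varieties over $k$ of dimension $d\geq1$, and let $V\subseteq\prod_iW_i$ be an irreducible subvariety dominating each $W_i$. Then $V$ is special if and only if, for some $r$, it admits no powersaving in degree $r$.
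\end{theorem}

\subsection{Background and motivation}
Elekes and Szabó \cite{ES} discovered that a non-degenerate complex surface which is rich in grid points must come from an algebraic group. Building on ideas of Hrushovski \cite{Hr}, Bays and Breuillard \cite[Theorems~1.4 and~1.11]{BB} completed the qualitative picture over $\mathbb{C}$: in every arity and dimension, the varieties without powersaving are precisely the special ones.

Bays and Martin \cite{BM} proved incidence bounds for fields having a valuation with finite residue field. They deduced one implication for $d=1$: a variety without powersaving corresponds to a product of subgroups of powers of 1-dimensional groups \cite[Theorem~7.1]{BM}. They left open both the converse, warning that its statement might have to change, and the case $d>1$ \cite[Remark~7.2]{BM}. The incidence theory has since advanced. Tartarotti \cite{Ta} made the exponents independent of the residue field, and Lewko \cite{Le} and Miao-Xie \cite{MX} proved the Szemerédi-Trotter theorem for sets which are small relative to $p$.

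Incidence bounds serve to produce the group, and the remaining difficulty is to decide which subgroups of its powers occur. Over $\mathbb{C}$ all connected subgroups of $\Ga^l$ do. In characteristic $p$ there are far more of them, and we find that the answer is arithmetic. The subgroup
\begin{equation}\label{e:example}
\{(x,\;y,\;x+y,\;x+\theta y,\;x+y^p)\}\leq\Ga^5
\end{equation}
admits a powersaving in every degree over $\F_p(\theta)$, so the converse to the theorem of Bays and Martin is false. Theorem~\ref{t:main} gives the correct statement, and Theorem~\ref{t:perfect} shows that adjoining $p$-th roots restores the characteristic 0 answer.

Sections~\ref{s:geom} and~\ref{s:grids} prove Theorem~\ref{t:perfect}. The first of these adapts \cite{EH} and \cite[Appendix]{BB}, and the second uses amenability of division rings in the sense of Elek \cite{El}. The main work is in Sections~\ref{s:nonexp} and~\ref{s:drinfeld}. From large grids on a subgroup of $\Ga^l$ we extract a division subring of $\D$, and we constrain its leading coefficients by differentiating and comparing heights, a standard device in diophantine approximation over function fields. We then turn this constraint into a Drinfeld module. That last step borrows the use of bounded power series from Tamagawa's work on the Tate conjecture \cite{Tam}, and the use of the highest slope from de Jong \cite{dJ}.

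\section{Preliminaries}\label{s:prelim}

\subsection{Powersaving}
Varieties are quasi-projective over $k$, with fixed embeddings. Let $V\subseteq\prod_iW_i$ be as in Theorem~\ref{t:perfect}, with $K$ now arbitrary. Two subvarieties of products are in \defn{co-ordinatewise correspondence} if, after permuting co-ordinates, they have generic points $(a_i)_i$ and $(a_i')_i$ with each $a_i$ interalgebraic with $a_i'$ over $k$.

\begin{definition}[cf.\ \cite{BB}]
A finite $X\subseteq W_i$ is in \defn{$c$-general position} if $|X\cap W'|\leq|X|^{1/c}$ for each irreducible closed $W'\subsetneq W_i$ of degree at most $c$. We say $V$ \defn{admits a powersaving in degree $r$} if there are $c,C,\eps>0$ such that $|V\cap\prod_iX_i|\leq CN^{\dim V-\eps}$ whenever each $X_i\subseteq W_i$ is a set in $c$-general position consisting of at most $N^d$ points of degree at most $r$ over $K$.
\end{definition}

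For $d=1$ general position is automatic, so this is the notion in Theorem~\ref{t:main}.

\begin{notation*}
A star denotes the ultrapower by a fixed non-principal ultrafilter on $\mathbb{N}$. Let $\Omega:=\bigcup_r\ns{K_r}$, the algebraic closure of $\ns K$ in $\ns k$. Given an infinite $N\in\ns{\mathbb{N}}$, the \defn{scale}, and an internal set $X$, let $\delta(X)$ be the standard part of $\log|X|/\log N$.
\end{notation*}

A \defn{witness} for $V$ consists of internal sets $X_i\subseteq W_i(\Omega)$ of points of bounded degree over $\ns K$ such that $\delta(X_i)\leq d$, such that $\delta(X_i\cap W')\leq0$ for all closed $W'\subsetneq W_i$ over $\ns k$, and such that $\delta(V\cap\prod_iX_i)\geq\dim V$.

\begin{lemma}\label{l:witness}
$V$ has a witness at some scale if and only if it admits no powersaving in some degree. Having a witness at a given scale is invariant under co-ordinatewise correspondence, and holds for a product if and only if it holds for each factor.
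\end{lemma}
\begin{proof}
The first two conditions on the $X_i$ imply that $\delta(V'\cap\prod_iX_i)\leq\dim V'$ for every subvariety $V'$ over $\ns k$. This follows by induction on $n$, since the fibres of $V'\to W_1$ of dimension greater than $\dim V'-d$ lie over a proper closed subset. The same count shows that $\delta(X_i)=d$ in a witness. The first assertion now follows from \L o\'s's theorem, and the assertion on products is immediate.

The bound also allows us to discard a proper closed subset of $V$. So we may assume a given correspondence is finite-to-finite in each co-ordinate, and then the images of the $X_i$ form a witness.
\end{proof}

\subsection{Quasi-endomorphisms}
Let $G$ be a connected commutative algebraic group over $k$. A \defn{quasi-endomorphism} is a connected algebraic subgroup of $G\times G$ whose first projection is surjective with finite kernel. These form a ring $\End^0(G)$ which acts on $G(\Omega)/G(k)$, and each is determined by its value at a generic point. If $G$ is semiabelian then $\End^0(G)=\mathbb{Q}\otimes\End(G)$, while $\End^0(\Ga^d)=\Mat_d(\D)$. We write $sX$ for the image of a set $X$ under the correspondence $s$.

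\begin{definition}
Let $D\subseteq\End^0(G)$ be a division subring and $B\in\Mat_{l\times m}(D)$. Let $H_B\leq G^l$ be the connected algebraic subgroup which modulo $k$-points is $\{Bx:x\in G^m\}$. We call $V$ \defn{special} if it is in co-ordinatewise correspondence with a product of such groups $H_B$, with $\dim G=d$ in each factor.
\end{definition}

We view $\D$ inside the twisted Laurent series ring $\Dh:=k((\tau^{-1}))$, where $\tau a=a^p\tau$. If $\xi=a\tau^i+(\text{lower terms})$ with $a\neq0$, we set $\deg\xi:=i$ and $\lc(\xi):=a$. For any subfield $L\leq k$, every left ideal of $L\{\tau\}$ is principal. So the elements $f^{-1}g$ with $f,g\in L\{\tau\}$ form a division ring $L(\tau)$, whose elements have coefficients in the perfect closure of $L$. If $L$ is perfect, any finite subset of $L(\tau)$ also has a common right denominator in $L\{\tau\}$.

\begin{fact}[{\cite[Section~4.7]{Goss}}]\label{f:goss}
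$\End(\phi)$ is a finitely generated $\F_p[\phi]$-module. If $f\phi=\phi'f$, where $0\neq f\in k\{\tau\}$ and $\phi'\in k\{\tau\}$ has the same constant term as $\phi$, then $k\{\tau\}f$ contains a non-zero element of $\F_p[\phi]$.
\end{fact}

It follows that the centraliser of $\phi$ in $\D$ is $\End(\phi)\otimes_{\F_p[\phi]}\F_p(\phi)=\End^0(\phi)$. Indeed, if $s\neq0$ commutes with $\phi$ and $f$ generates the left ideal $\{g\in k\{\tau\}:gs\in k\{\tau\}\}$, then $f\phi=\phi'f$ for some $\phi'$. If the constant term of $\phi$ is transcendental, then $s$ and hence $f$ have $\tau$-adic order $0$, so the constant terms of $\phi$ and $\phi'$ agree. Otherwise we arrange this by multiplying $f$ on the left by a power of $\tau$.

\section{Projective geometries in positive characteristic}\label{s:geom}

In this section $K$ admits a valuation with finite residue field, as does every finitely generated field \cite[Lemma~4.1]{BM}. Fix a witness $(X_i)_i$ for $V$, and a countable algebraically closed $k_0\leq k$ over which the varieties are defined. We write $\acl$, $\trd$ and $\sim$ for field-theoretic algebraic closure, transcendence degree and interalgebraicity over $k_0$.

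As in \cite[2.1]{BB}, expand $\ns k$ by constants for $k_0$ and countably many internal relations, including the $X_i$ and the $\ns{K_r}$, so that $\delta$ is continuous. For countable $A$, let $\delta(a/A)$ be the infimum of $\delta$ on $A$-definable sets containing $a$. Then $\delta(ab/A)=\delta(a/bA)+\delta(b/A)$, and every partial type over $A$ has a realisation of full dimension. A set $P$ of tuples is \defn{coherent} if $\delta=\trd$ on finite sequences from $P$, and $\delta(a/A)=0$ whenever $a\in P$ and $\trd(a/A)<\trd(a)$.

\begin{fact}\label{f:modular}
Every coherent $P\subseteq\Omega^{<\omega}$ is contained in a coherent set of tuples from $\acl(P)$ on which $\acl$ induces a modular pregeometry.
\end{fact}

This is \cite[Theorem~5.9]{BB}, applied to the coherent closure of $P$; it is extended to the present setting in the proof of \cite[Theorem~7.1]{BM}. It is our only use of incidence bounds. We also need two results from stability theory. For commutative $G$ over $k_0$, put $\overline G:=G(\Omega)/G(k_0)$.

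\begin{fact}\label{f:config}
\begin{enumerate}[(a)]
\item (Group configuration; \cite[Chapter~5]{Pi}, \cite[Section~3]{BB}.) Suppose the subsets of six tuples $a_1,a_2,a_3,a_{12},a_{23},a_{123}$ have transcendence degrees $d$ times the ranks of the corresponding subsets of $e_1,e_2,e_3,e_1+e_2,e_2+e_3,e_1+e_2+e_3$, for independent vectors $e_i$. Then the tuples are respectively interalgebraic with $g_1,g_2,g_3,g_1g_2,g_2g_3,g_1g_2g_3$, for independent generics $g_i$ of a connected $d$-dimensional algebraic group over $k_0$.
\item (\cite{Zi}.) Let $G,G'$ be connected and commutative, and let $(g_1,g_2)\in G^2$ and $(g_1',g_2')\in G'^2$ be generic, with $g_i\sim g_i'$ and $g_1+g_2\sim g_1'+g_2'$. Then some connected subgroup of $G\times G'$ over $k_0$, projecting onto both factors with finite kernels, induces an isomorphism $\overline G\to\overline{G'}$ with $g_i\mapsto g_i'$.
\end{enumerate}
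\end{fact}

\begin{lemma}\label{l:EH}
Let $E$ be a vector space of finite dimension at least $4$ over a division ring $D$, and let $E'$ be a hyperplane. Suppose tuples $[e]$ from $\Omega$ are given for $e\in E\setminus\{0\}$, with $\trd([e_1],\ldots,[e_l])=d\dim\langle e_1,\ldots,e_l\rangle$ for all $e_1,\ldots,e_l$. Then there are a connected commutative $d$-dimensional group $G$ over $k_0$, an embedding $D\to\End^0(G)$, and a $D$-linear map $\gamma:E'\to\overline G$ with $\gamma(e)\sim[e]$ for $e\neq0$.
\end{lemma}
\begin{proof}
For independent $e_1,e_2,e_3$, take $G$ and $g_i$ from Fact~\ref{f:config}(a), and let $w:=[e_1+e_3]\in\acl(g_1,g_3)$. The locus of $(g_2,g_1g_2g_3)$ over $\acl(g_1,g_3)$ is the graph of $x\mapsto g_1xg_3$. Its locus over $\acl(w)$ also has dimension $d$, so this map is defined over $\acl(w)$. The pairs giving the same map are the $(g_1z,z^{-1}g_3)$ with $z$ central, so the centre has dimension at least $\trd(g_1,g_3/w)=d$. Hence $G$ is commutative, and $g_1+g_3\sim w$. Thus
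\begin{equation}\label{e:cube}
\textstyle\sum_{i\in I}g_i\sim[\sum_{i\in I}e_i]\qquad\text{for all }\emptyset\neq I\subseteq\{1,2,3\}.
\end{equation}

Fix $e_0\notin E'$. By \eqref{e:cube} we can fix $G$ and $g_0\sim[e_0]$ such that, for at least one non-zero $e\in E'$, there is $\gamma(e)\in\overline G$ with
$$\gamma(e)\sim[e],\qquad g_0+\gamma(e)\sim[e_0+e].$$
For any $e$ there is at most one such $\gamma(e)$, by Fact~\ref{f:config}(b), since a quasi-endomorphism fixing $g_0$ is the identity. Suppose $\gamma(e)$ exists and $e'\in E'$ is independent of $e$. Apply \eqref{e:cube} to $e_0,e,e'$, and transport the result to $G$ by Fact~\ref{f:config}(b). We find that $\gamma(e')$ and $\gamma(e+e')$ exist, and that $\gamma(e+e')=\gamma(e)+\gamma(e')$. So, setting $\gamma(0):=0$, the map $\gamma$ is defined on all of $E'$. It is additive on dependent pairs too, as one sees by adding a third vector outside their span.

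Let $s\in D^\times$. For independent $e,e'\in E'$, Fact~\ref{f:config}(b) gives $\alpha_s\in\End^0(G)$ with $\gamma(se)=\alpha_s\gamma(e)$ and $\gamma(se')=\alpha_s\gamma(e')$. Either equation determines $\alpha_s$, so it does not depend on $e,e'$. Then $s\mapsto\alpha_s$ is the required embedding.
\end{proof}

\begin{proposition}\label{p:special}
If $V$ has a witness, then $V$ is special.
\end{proposition}
\begin{proof}
By general position and additivity, $\delta(b/A)\leq\trd(b/A)$ for every $A$ and every sequence $b$ of points of the $X_i$. Hence if $\delta(b)\geq\trd(b)$, the entries of $b$ form a coherent set. Take $a\in V\cap\prod_iX_i$ with $\delta(a)=\dim V$. Then $a$ is generic in $V$ and coherent, so $\trd/d$ is the rank function of a matroid on its entries. As $V$ is the product of the loci of the connected components, we may assume this matroid is connected, say of rank $m$. If $m=1$, then $V$ corresponds to the diagonal in $(\Ga^d)^n$.

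If $m\geq2$, take realisations $a',a''$ of the type of $a$ over $a_1$ with $\delta(a'/a)=\delta(a''/aa')=(m-1)d$. Then $\delta(aa'a'')=(3m-2)d\geq\trd(aa'a'')$. So the entries of $aa'a''$ form a coherent set, whose matroid is connected of rank $3m-2\geq4$. The modular geometry provided by Fact~\ref{f:modular} is spanned by this set. It is therefore connected, and all its points have transcendence degree $d$. By the Veblen-Young theorem it is the projective space of a vector space $E$ over a division ring. Since $m<3m-2$, the $a_i$ lie in a hyperplane, and we conclude by Lemma~\ref{l:EH}.
\end{proof}

\section{Constructing grids}\label{s:grids}

Let $D\subseteq\End^0(G)$ be a division ring, with $\dim G=d$. If $D$ has characteristic $0$, then $G$ has finite $p$-torsion and so is semiabelian. Otherwise $pG=0$, and $G\cong\Ga^d$ by \cite[VII, Proposition~11]{Se}.

\begin{lemma}\label{l:folner}
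For any $s_1,\ldots,s_l\in D$ and $\eps>0$ there is a finite set $U$ with $\{0\}\subsetneq U\subseteq D$ and $|\sum_js_jU|\leq|U|^{1+\eps}$.
\end{lemma}
\begin{proof}
In the semiabelian case $D$ is finite-dimensional over $\mathbb{Q}$, and a large box in a lattice suffices. So let $G=\Ga^d$, and write $\dim$ for dimension over $\F_p$.

We first treat $D=\D$. Multiplying on the left by a common denominator, we may assume the $s_j$ lie in $k\{\tau\}$ and have degree at most $e$. Take $J$ much larger than $e$. Let $Y_\nu\subseteq k$ be spanned over $\F_p$ by the monomials of degree at most $\nu$ in the elements $c^{1/p^i}$, where $i<J+e$ and $c$ is a coefficient of some $s_j$. Then
$$\textstyle s_j\bigoplus_{i<J}\tau^iY_\nu\subseteq\bigoplus_{i<J+e}\tau^iY_{\nu+1}.$$
As $\dim Y_\nu$ grows polynomially, $U:=\bigoplus_{i<J}\tau^iY_\nu$ works for a suitable $\nu$.

In general, apply this to the matrix entries of the $s_j$ and take the $d$-th cartesian power. We obtain a non-zero finite subgroup $Y\leq\D^d$ with $\dim\sum_js_jY\leq(1+\eps)\dim Y$. Choose co-ordinates on the left $D$-span of $Y$, and put
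$$U_i(Y):=\{y_i:y\in Y,\ y_1=\cdots=y_{i-1}=0\}\subseteq D.$$
Then $\dim Y=\sum_i\dim U_i(Y)$, and $\sum_js_jU_i(Y)\subseteq U_i(\sum_js_jY)$. So some non-zero $U_i(Y)$ is as required.
\end{proof}

\begin{definition}
$D$ is \defn{rational} if $G$ is defined over a finite extension $L$ of $K$ such that $G(L)$ is Zariski dense, and such that for each finite $S\subseteq D$ there is an isogeny $\sigma:G\to G$ for which every element of $S\sigma$ is an endomorphism defined over $L$.
\end{definition}

\begin{example}\label{x:rational}
The following are rational.
\begin{enumerate}[(a)]
\item Any $D$, if $G$ is semiabelian. Here $\sigma$ is an integer. For density, note that $k\neq\overline{\F}_p$ in both our theorems, so each non-trivial quotient of $G$ has a non-torsion $k$-point \cite[Theorem~10.1]{FJ}. Hence $G(k)$ has a finitely generated dense subgroup.
\item A finitely generated subfield of $k$ acting on $\Ga$, with $\sigma=1$.
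\item $\End^0(\phi)$, with $\sigma\in\F_p[\phi]$, by Fact~\ref{f:goss}.
\item Any finitely generated $D\subseteq\Mat_d(\D)$, if $K$ is perfect. Indeed $D\subseteq\Mat_d(L(\tau))$ for some finite $L/K$, and we take $\sigma$ to be a common right denominator.
\end{enumerate}
\end{example}

\begin{proposition}\label{p:construct}
If $D$ is rational and $B\in\Mat_{l\times m}(D)$ has no zero row, then $H_B$ has a witness at every scale.
\end{proposition}
\begin{proof}
We may assume $B$ has rank $m$, so $\dim H_B=md$. Fix $c\in\mathbb{N}$. By Lemma~\ref{l:folner}, take $U$ such that $U':=\sum_{i,j}b_{ji}U$ has size at most $|U|^{1+1/c}$. Take $\sigma$ for $U\cup U'$. For $J\in\mathbb{N}$, $g\in G^J$ and $u\in U'^J$, put $u\cdot g:=\sum_\nu u_\nu\sigma g_\nu$, and let $X:=U'^J\cdot g$.

Suppose first that $g$ is generic over $k$. Then the points $u\cdot g$ are distinct, and left $D$-independent vectors $u$ give independent generic points of $G$. There is $c'$, depending only on $G$ and $c$, such that any irreducible closed $W'\subsetneq G$ of degree at most $c$ is defined over a field of transcendence degree at most $c'$ over $k$. Counting transcendence degrees, $W'$ cannot contain $c'+1$ independent generics. So the $u$ with $u\cdot g\in W'$ span a space of dimension at most $c'$, which projects injectively to at most $c'$ co-ordinates. Hence
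$$|X|=|U'|^J,\qquad |X\cap W'|\leq|U'|^{c'}\text{ for all such }W'.$$
These conditions on $g$ are constructible, so by density they hold for some $g\in G(L)^J$. Then $X\subseteq G(L)$.

For $u_1,\ldots,u_m\in U^J$, the homomorphism $g\mapsto((\sum_ib_{ji}u_i)\cdot g)_j$ has connected image contained in $H_B$. This gives $|U|^{mJ}\geq|X|^{m/(1+1/c)}$ distinct points of $H_B\cap X^l$. By varying $J$ we can bring $|X|$ within a factor $|U'|$ of any prescribed size. Letting $c$ tend to infinity slowly enough, we obtain a witness at any given scale.
\end{proof}

Theorem~\ref{t:perfect} now follows from Lemma~\ref{l:witness}, Propositions~\ref{p:special} and~\ref{p:construct}, and Example~\ref{x:rational}(a),(d), since we may replace $D$ by the division ring generated by the entries of $B$.

\section{Non-expanding division rings}\label{s:nonexp}

From now on $K$ is finitely generated and $G=\Ga$. For internal $X,Y\subseteq\ns k$, write $X\approx Y$ if $\delta(X)=\delta(Y)=\delta(X-Y)=1$.

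\begin{definition}
A finitely generated division ring $D\subseteq\D$ is \defn{non-expanding} if, for some scale and some $r$, there is an internal $X\subseteq\ns{K_r}$ with $sX\approx X$ for all $s\in D^\times$.
\end{definition}

This is unaffected by replacing $K$ with a finite extension. The aim of this section and the next is to prove the following.

\begin{theorem}\label{t:rings}
A non-expanding division ring is conjugate in $\D$ to a subring of $k$ or of $\End^0(\phi)$ for some Drinfeld module $\phi$.
\end{theorem}

\subsection{Sumsets}
The relation $\approx$ is preserved by translating either set, by passing to subsets with $\delta=1$, and by applying an element of $\D^\times$ to both sets. The Ruzsa inequalities and the Balog-Szemerédi-Gowers theorem take the following form.

\begin{fact}[{\cite[Chapter~2]{TV}}]\label{f:ruzsa}
\begin{enumerate}[(a)]
\item $\approx$ is symmetric and transitive, and $X\approx Y\approx Y'$ implies $X\approx Y-Y'$.
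\item If $\delta(X),\delta(Y)\leq1$, and $Z\subseteq X\times Y$ has $\delta(Z)=2$ and $\delta(\{x+y:(x,y)\in Z\})\leq1$, then $X'\approx X'$ for some internal $X'\subseteq X$.
\end{enumerate}
\end{fact}

The next lemma is a version of a familiar observation from sum-product theory (cf.\ \cite[Section~2.8]{TV}).

\begin{lemma}\label{l:ring}
If $X\approx X$, then $\{s\in\D^\times:sX\approx X\}\cup\{0\}$ is a division ring.
\end{lemma}
\begin{proof}
Apply Fact~\ref{f:ruzsa}(a) to the inclusions $(ss')X\subseteq s(s'X)$, $X\subseteq s^{-1}(sX)$ and $(s-s')X\subseteq sX-s'X$.
\end{proof}

Call $B\in\Mat_{l\times m}(\D)$ \defn{normalised} if its first $m$ rows form the identity matrix, and the pairs $\{i,j\}$ with $i\leq m<j$ and $b_{ji}=1$ form a connected graph on $\{1,\ldots,l\}$.

\begin{lemma}\label{l:entries}
If $B$ is normalised and $H_B$ has a witness, then the entries of $B$ generate a non-expanding division ring.
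\end{lemma}
\begin{proof}
If $m=1$ they generate $\F_p$, and an internal additive subgroup will do for $X$. Let $m\geq2$. The rows of $B$ then form a connected matroid of rank at least $2$, so each lies in a circuit of size at least $3$.

We first shrink the witness so that $X_i\approx X_i$, treating each $i$ in turn. Let $Z:=H_B\cap\prod_jX_j$. Discard the points of $X_i$ whose fibre in $Z$ has size less than $|Z|/2|X_i|$. After this, replacing $X_i$ by any subset with $\delta=1$ leaves a witness. Take a circuit containing distinct indices $i,i',j$. It gives a relation $\sum_\nu f_\nu(x_\nu)=0$ on $H_B$, with non-zero $f_\nu\in k\{\tau\}$ indexed by the circuit. Remove $j$ from the circuit and extend what remains to a basis. Fixing suitable values for the $m-2$ basis co-ordinates other than $i,i'$, we find a set of pairs $(x_i,x_{i'})\in X_i\times X_{i'}$ with $\delta=2$ on which $f_i(x_i)+f_{i'}(x_{i'})$ lies in a translate of $-f_j(X_j)$. Fact~\ref{f:ruzsa}(b), pulled back along $f_i$, gives the required subset of $X_i$.

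Now let $i\leq m<j$ with $b_{ji}\neq0$. Fixing suitable values for the first $m$ co-ordinates other than $i$, we find a subset of $X_i\times X_j$ with $\delta=1$ lying in finitely many cosets of the correspondence $b_{ji}$. So $X_j$ meets a translate of $b_{ji}X_i$ in a set with $\delta=1$, whence $X_j\approx b_{ji}X_i$. Since $B$ is normalised, $X_j\approx X_1$ for all $j$. Thus $b_{ji}X_1\approx X_1$, and Lemma~\ref{l:ring} applies.
\end{proof}

\subsection{Reduction to a single field}
A set of points of bounded degree may generate an infinite extension. We deal with this by a lemma in the spirit of B.~H.~Neumann's theorem on groups with bounded conjugacy classes.

\begin{lemma}\label{l:neumann}
Let a group $\Gamma$ act linearly on an $\F_p$-vector space, and let $U$ be a subspace (not necessarily invariant) whose elements have orbits of bounded size. Then there is a finite $U_0\subseteq U$ such that $\{\sigma u-u: u\in U,\ \sigma\text{ fixes }U_0\text{ pointwise}\}$ is finite.
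\end{lemma}
\begin{proof}
We induct on the largest orbit size $\rho$, the case $\rho=1$ being trivial. Let $u_0\in U$ have an orbit of size $\rho>1$ and stabiliser $\Gamma_0$. Let $T$ be the finite $\Gamma$-invariant group generated by the $\sigma u_0-u_0$. It suffices to show that each $u\in U$ has $\Gamma_0$-orbit modulo $T$ of size less than $\rho$.

If not, then $\Gamma u=\Gamma_0u$ has distinct elements modulo $T$, and $\Gamma(u+u_0)=\Gamma_0u+u_0$. So for any $\sigma\in\Gamma$ there is $\sigma_0\in\Gamma_0$ with $\sigma u+\sigma u_0=\sigma_0u+u_0$. Reducing modulo $T$ gives $\sigma u=\sigma_0u$, so $\sigma u_0=u_0$. This contradicts $\rho>1$.
\end{proof}

Write $K\{\tau\}D$ for the left $K\{\tau\}$-submodule of $\D$ generated by $D$.

\begin{proposition}\label{p:ev}
Let $D$ be non-expanding. After conjugating $D$ and replacing $K$ by a finite extension, we have $D\subseteq K(\tau)$, and there are a finite separable extension $F$ of $\ns K$ and a $K\{\tau\}$-linear map $\ev:K\{\tau\}D\to F$ with $\ev(1)\notin k$.
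\end{proposition}
\begin{proof}
Enlarge $K$ so that $D\subseteq K(\tau)$, and take $X$ as in the definition. For finite $S\subseteq D^\times$ containing $1$, let $G_S\leq\Ga^S$ be the 1-dimensional group $H_B$ for the column $B=(s)_{s\in S}$. Consider the map
$$\textstyle\{x\in G_S:x_1\in X\}\times X^S\to\prod_{s\in S}(X-sX),\qquad(x,y)\mapsto y-x.$$
Its domain has $\delta=|S|+1$ and its codomain has $\delta=|S|$, so it has an infinite fibre. Taking differences within this fibre, we see that $G_S\cap(X-X)^S$ is infinite. Now $G_S$ is finite over its first co-ordinate, and $k$ and $D$ are countable. So by $\aleph_1$-saturation there are $x_s\in X-X$ for $s\in D^\times$ such that $x_1\notin k$ and $(x_s)_{s\in S}\in G_S$ for every $S$. Put $x_0:=0$.

If $\sum_sf_ss=0$ with $f_s\in k\{\tau\}$, then $\sum_sf_s(x_s)$ vanishes identically on the connected group $G_S$. So $s\mapsto x_s$ extends to a $k\{\tau\}$-linear map $\ev_0:k\{\tau\}D\to\Omega$. In particular the $x_s$ form an additive group $U$, whose elements have degree at most $r^2$ over $\ns K$.

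Let $\Gamma:=\operatorname{Aut}(\Omega/\ns K(x_1))$. If $s=f^{-1}g$ with $f,g\in K\{\tau\}$, then $f(x_s)=g(x_1)$, so $\sigma x_s-x_s\in\ker f\subseteq k$ for $\sigma\in\Gamma$. Hence the finite set given by Lemma~\ref{l:neumann} lies in $k$, and is killed by some non-zero $\pi\in k\{\tau\}$. Enlarge $K$ so that $\pi\in K\{\tau\}$. Then $\pi(U)$ is fixed pointwise by $\operatorname{Aut}(\Omega/\ns K(x_1,U_0))$, so is purely inseparable over a finite separable extension $F_0$ of $\ns K$. As degrees are bounded, $\pi(U)\subseteq F:=F_0^{1/Q}$ for some power $Q$ of $p$. Finally, replace $K$ by $K^{1/Q}$ and $D$ by $\pi D\pi^{-1}$, and set $\ev(\xi):=\ev_0(\xi\pi)$.
\end{proof}

\subsection{Heights}\label{s:heights}
Write $K$ as a finite separable extension of $K_0=\F_p(\theta_1,\ldots,\theta_e)$, the function field of $\mathbb{P}^e$. For $w\in k$, define the polar $\mathbb{Q}$-divisor
$$[w]:=\sum_P\max_{v|P}\max(0,-v(w))\cdot P,$$
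where $P$ ranges over the prime divisors of $\mathbb{P}^e$ and $v$ over the extensions of $\operatorname{ord}_P$ to $k$. Let $\rad(w)$ be the reduced divisor with the same support, and let $h(w):=\deg[w]$. We use the following elementary properties.
\begin{enumerate}[(H1)]
\item $[w+w']\leq\max([w],[w'])$ and $[ww']\leq[w]+[w']$, and conjugates over $K_0$ have the same divisor.
\item If $w\neq0$ has degree at most $r$ over $K_0$, then $\deg\rad(w)\leq rh(w)$ and, by taking norms, $h(1/w)\leq2rh(w)$. There are finitely many such $w$ of bounded height.
\item For non-zero $f\in k\{\tau\}$, the difference $[f(w)]-p^{\deg f}[w]$ lies between two divisors depending only on $f$.
\end{enumerate}

\begin{lemma}\label{l:deriv}
Let $\partial$ be one of the $\partial/\partial\theta_i$. Let $L/K_0$ be separable of degree at most $r$, and generated by elements of height at most $H$. Then for $w\in L$,
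$$h(\partial w)\leq h(w)+\deg\rad(w)+O_r(H).$$
\end{lemma}
\begin{proof}
For $a\in K_0$ we have $[\partial a]\leq[a]+\rad(a)$. Choose a basis $(b_j)$ of $L/K_0$ consisting of monomials of degree less than $r$ in the generators, and let $(b_j')$ be the dual basis for the trace form. By (H1) and (H2), the heights of $b_j$, $b_j'$ and $\partial b_j$ are $O_r(H)$; use Cramer's rule for $b_j'$, and differentiate the minimal polynomial for $\partial b_j$.

Now $w=\sum_ja_jb_j$ with $a_j=\operatorname{Tr}(wb_j')$, so $[a_j]\leq[w]+[b_j']$. Differentiating,
$$\textstyle[\partial w]\leq[w]+\rad(w)+\sum_j\big([b_j']+\rad(b_j')+[b_j]+[\partial b_j]\big),$$
and we take degrees.
\end{proof}

\begin{proposition}\label{p:lc}
In the situation of Proposition~\ref{p:ev} there is $C$ with the following property. Let $\xi,\xi'\in K\{\tau\}D$ be non-zero of equal degree, and let $Q$ be the degree over $K$ of $a:=\lc(\xi')/\lc(\xi)$. Then $Q=1$ or $Q\leq C\min(1,p^{-\deg\xi})$.
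\end{proposition}
\begin{proof}
We may assume $F$ is generated over $\ns K$ by finitely many values of $\ev$. By \L o\'s's theorem the estimates above apply in $F$. Let $x:=\ev(1)$. By (H2), $h(x)$ is infinite, and we measure heights and degrees of divisors in units of $h(x)$, ignoring infinitesimals. If $0\neq\zeta=f^{-1}g\in K\{\tau\}D$ with $f,g\in K\{\tau\}$, then $f(\ev\zeta)=g(x)$. So by (H3), $\ev\zeta$ has height $p^{\deg\zeta}$, and has the same poles as $x$ outside a standard finite set.

Suppose $Q>1$. Since $a$ is purely inseparable over $K$, we have $Q=p^j$ and $b:=a^Q\in K\setminus K^p$. Choose $\partial$ with $\partial b\neq0$. Put $y:=\ev\xi$, $y':=\ev\xi'$, $\lambda:=p^{\deg\xi}$, and
$$w:=\ev(\tau^j\xi'-b\tau^j\xi)=y'^Q-by^Q.$$
The leading terms of $\tau^j\xi'$ and $b\tau^j\xi$ cancel, so $w$ has height at most $Q\lambda/p$. But $\partial w=-(\partial b)y^Q$ has height $Q\lambda$.

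Comparing the poles of $w$ with those of $x$ and of $y$, (H2) gives $\deg\rad(w)=O(\min(1,\lambda))$. Moreover $w$ lies both in $F$, which has generators of height $O(1)$, and in $\ns K(y,y')$, which has generators of height at most $\lambda$. So Lemma~\ref{l:deriv} yields
$$Q\lambda\leq Q\lambda/p+O(\min(1,\lambda)),$$
with implied constant independent of $\xi,\xi'$.
\end{proof}

\begin{definition}
A division ring $D\subseteq K(\tau)$ is \defn{split} over $K$ if $\lc(\xi')/\lc(\xi)\in K$ for all non-zero $\xi,\xi'\in K\{\tau\}D$ of equal degree.
\end{definition}

Equivalently, each finite-dimensional $K$-subspace of $K\{\tau\}D$ has a basis of elements of distinct degrees. So splitness passes to algebraic extensions of $K$, and it implies that $K$-independent elements of $K\{\tau\}D$ are $k$-independent.

\begin{corollary}\label{c:dichotomy}
A non-expanding $D$ is conjugate either to a subfield of $k$, or to a division ring which is split over a finite extension of $K$ and contains an element of positive degree.
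\end{corollary}
\begin{proof}
Apply Propositions~\ref{p:ev} and~\ref{p:lc}. Suppose $t\in D$ has positive degree. Replacing $\xi,\xi'$ by $\xi t^i,\xi't^i$ does not change $a$ but makes $\deg\xi$ arbitrarily large. So $Q=1$, and $D$ is split.

Otherwise all elements of $D^\times$ have degree $0$, so $\lc$ embeds $D$ in $k$ and $D$ is commutative. We claim that the left $k$-span $kD$ is finite-dimensional. This is clear if $D$ is finite. If not, some $t\in D$ has transcendental leading coefficient $\theta$. For $\xi\in K\{\tau\}D$ of degree $-i$ we have $\lc(\xi t)/\lc(\xi)=\theta^{1/p^i}$, whose degree over $K$ tends to infinity with $i$. So $i$ is bounded above, and only finitely many degrees occur in $KD$. In each degree the ratios of leading coefficients lie in a fixed finite extension $K^{1/Q}$ of $K$, and the claim follows.

The right multiplications by $D$ on $kD$ commute, so they have a common eigenvector $u$. Then $uDu^{-1}\subseteq k$.
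\end{proof}

\section{Split division rings and Drinfeld modules}\label{s:drinfeld}

Let $t\in\D$ have degree $n>0$, and let $\Cen(t)$ be its centraliser in $\D$. Make $\D$ a module over the polynomial ring $k[T]$, with $k$ acting on the left and $T$ acting as right multiplication by $t$. Comparing degrees, this module is torsion-free. Left multiplication by $\tau$ is semilinear for the automorphism of $k[T]$ which raises coefficients to the $p$-th power. Let
$$M:=k\{\tau\}\F_p[t].$$
If $t=f^{-1}g$, then $\deg g>\deg f$, and the relations $\tau^ig=\tau^ift$ show that $M$ is finitely generated over $k[T]$.

\subsection{Centralisers}
\begin{lemma}\label{l:cent}
$\Cen(t)$ is finite-dimensional over $\F_p(t)$. If $\Cen(t)\subseteq K(\tau)$ and $\F_p(t)$ is split over $K$, then so is $\Cen(t)$.
\end{lemma}
\begin{proof}
Let $M_0$ be a non-zero $\tau$-stable $k[T]$-submodule of $M$ of least rank. Any two non-zero left $k\{\tau\}$-submodules of $\D$ meet non-trivially, so for $s\in\Cen(t)^\times$ the module $M_0\cap M_0s$ has the same rank. Hence $\Cen(t)$ acts faithfully on $M_0\otimes k(T)$, commuting with the semilinear bijection $\tau$. Endomorphisms commuting with $\tau$ which are independent over the fixed field $\F_p(T)$ remain independent over $k(T)$. This proves the first assertion.

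Let $K^s$ be the separable closure of $K$, and let $\widehat M$ be the closure of $K^s\{\tau\}\F_p(t)$ in $\Dh$. By splitness, the leading coefficients of $\widehat M$ in any degree $i\in\mathbb{Z}$ form, with $0$, a line over $K^s$. The additive map $\Phi(\xi):=\tau^n\xi t^{-1}$ preserves $\widehat M$ and preserves degrees. In a co-ordinate on each line it has the form $y\mapsto\alpha y^{p^n}$ with $\alpha\neq0$. So $\Phi-1$ is surjective on the line, with kernel of order $p^n$, and this kernel does not grow on extending scalars to $k$.

By successive approximation, each non-zero element of these kernels is the leading coefficient of a $\Phi$-fixed element of $\widehat M$. It follows that $\widehat M$ contains all $\Phi$-fixed elements of $\Dh$, and is the closure of their $K^s$-span. Right multiplication by $\Cen(t)$ commutes with $\Phi$, and therefore preserves $\widehat M$. So $K\{\tau\}\Cen(t)\subseteq\widehat M$, and the ratios of leading coefficients in question are both separable and purely inseparable over $K$.
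\end{proof}

\subsection{Bounded series}
Call $Y\subseteq k$ \defn{bounded} if the divisors $[y]$ for $y\in Y$ have a common upper bound. Sums and products of bounded sets are bounded. The next proof uses Hochster's argument for the direct summand theorem in characteristic $p$ \cite{Ho}.

\begin{lemma}\label{l:retract}
There is a $K$-linear map $\ell:k\to K$ with $\ell(1)=1$ which takes bounded sets to finite sets.
\end{lemma}
\begin{proof}
Let $L/K_0$ be finite, and let the coherent sheaf $\mathcal{A}$ be the integral closure of $\mathcal{O}=\mathcal{O}_{\mathbb{P}^e}$ in $L$. Clearing denominators in a $K_0$-linear retraction $L\to K_0$ gives a map $\alpha:\mathcal{A}\to\mathcal{O}(c)$ such that $\alpha(1)$ is a non-zero form of degree $c$. We may assume some monomial $\mu$ has coefficient $1$ in $\alpha(1)$. Let $Q>c$ be a power of $p$. A local section of $\mathcal{O}(c)$ is uniquely a sum $\sum_\nu g_\nu^Q\nu$ over the monomials $\nu$ in the homogeneous co-ordinates with all exponents less than $Q$; let $\beta$ send it to $g_\mu$, a local section of $\mathcal{O}$. Then $a\mapsto\beta(\alpha(a^Q))$ is an $\mathcal{O}$-linear retraction $\mathcal{A}\to\mathcal{O}$.

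For each $L$ there are only finitely many retractions, as $\operatorname{Hom}(\mathcal{A},\mathcal{O})$ is finite-dimensional over $\F_p$. So their inverse limit over $L$ is non-empty. This gives a $K_0$-linear $\ell_0:k\to K_0$ with $\ell_0(1)=1$ which, for each divisor $E$, maps $\{y:[y]\leq E\}$ into the finite set $H^0(\mathbb{P}^e,E)$.

The form $(a,b)\mapsto\ell_0(ab)$ on $K$ is non-degenerate, so we may define $\ell(y)\in K$ by requiring $\ell_0(a\ell(y))=\ell_0(ay)$ for all $a\in K$. This map is $K$-linear and fixes $1$, and $\ell(y)$ is determined by the $\ell_0(ay)$ for $a$ in a basis of $K/K_0$.
\end{proof}

\begin{fact}[Dieudonné-Manin; {\cite[Theorem~2.4.5]{La}}]\label{f:DM}
Let $\tau$ be a bijection of a finite-dimensional $k((z))$-vector space, semilinear for the map raising coefficients to the $p$-th power. Then there are $q\geq1$, a basis $(y_i)$ and integers $j_i$ with $\tau^qy_i=z^{j_i}y_i$.
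\end{fact}

\begin{proposition}\label{p:poly}
Suppose $\F_p(t)$ is split over $K$, and the multiplication map
$$\D\otimes_{\F_p(t)}\F_p((t^{-1}))\to\Dh$$
is injective. Then $t$ is conjugate in $\D$ to an element of $k\{\tau\}$.
\end{proposition}
\begin{proof}
Like $M$, the $K[T]$-module $K\{\tau\}\F_p[t]$ is finitely generated and torsion-free. Choose a basis. By splitness it is also a $k[T]$-basis of $M$, and we use it to identify $M$ with $k[T]^\rho$. Put $z:=1/T$ and $\mathcal{N}:=k((z))^\rho$. Then $\tau$ extends to a semilinear bijection of $k(z)^\rho$ and of $\mathcal{N}$. The inclusion of $M$ extends to a $k((z))$-linear map $\iota:\mathcal{N}\to\Dh$ commuting with $\tau$.

The space $\Dh$ has $k((z))$-basis $1,\tau,\ldots,\tau^{n-1}$. By splitness, repeatedly subtracting leading terms shows that elements of $K\{\tau\}\F_p(t)$ have co-ordinates in $K((z))$. So
\begin{equation}\label{e:kernel}
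\ker\iota\text{ is defined by linear equations over }K((z)).
\end{equation}
Take $q$, $y_i$, $j_i$ for $\mathcal{N}$ as in Fact~\ref{f:DM}, with $j:=j_1$ the largest of the $j_i$.

We claim that $j<0$. Suppose not. Then $\tau^q\iota(y_1)=\iota(y_1)t^{-j}$ forces $\iota(y_1)=0$, by comparing degrees. The operator $z^j\tau^{-q}$ fixes $y_1$ and maps the lattice $\bigoplus_ik[[z]]y_i$ into itself. By density, this lattice has a basis in $k(z)^\rho$. In that basis the co-ordinate vector $\eta\in k[[z]]^\rho$ of $y_1$ satisfies an equation
$$P\eta^{(q)}=A\eta,\qquad P\in1+zk[z],\quad A\in\Mat_\rho(k[z]),$$
where $(q)$ denotes raising coefficients to the power $p^q$. Solving for one coefficient at a time, choose $w\in1+zk[[z]]$ with $w^{(q)}=Pw$. Then $(w\eta)^{(q)}=Aw\eta$.

Let $E$ bound the polar divisors of the coefficients of $A$, and let $E_i$ be the maximum of the polar divisors of the coefficients of $w\eta$ up to $z^i$. The last equation and (H1) give $p^qE_i\leq E+E_i$, so $E_i\leq E$. Thus the coefficients of $w\eta$ form a bounded set. Returning to the original basis, clearing denominators and rescaling, we obtain $y\in\ker\iota$ whose set of coefficients is bounded and contains $1$.

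Apply the map $\ell$ of Lemma~\ref{l:retract} to each coefficient of $y$. This operation is $K((z))$-linear, so by \eqref{e:kernel} the result is a non-zero element of $\ker\iota$. It has only finitely many distinct coefficients, so its entries lie in $K\otimes_{\F_p}\F_p((z))$. It therefore comes from a non-zero element of
$$M\otimes_{\F_p[t]}\F_p((t^{-1}))\subseteq\D\otimes_{\F_p(t)}\F_p((t^{-1}))$$
which is killed by multiplication. This contradicts the hypothesis, and proves the claim.

Give $\mathcal{N}$ the maximum norm for the basis $(y_i)$, with $|z|=1/2$. By the claim, $\|\tau^{-q}\xi\|\leq\|\xi\|/2$. There is $c$ such that every point of $\mathcal{N}$ is within distance $c$ of $M=k[z^{-1}]^\rho$. Approximating $\tau^{-q}\xi$ in this way, we can write any $\xi\in M$ as $\tau^q\xi'+\xi''$ with $\xi',\xi''\in M$, where $\|\xi'\|\leq\max(\|\xi\|/2,c)$ and $\|\xi''\|$ is bounded independently of $\xi$. Each ball of $M$ is finite-dimensional over $k$, so $M$ is finitely generated over $k\{\tau\}$. Taking a common right denominator of the generators, and recalling that left ideals are principal, we get $M=k\{\tau\}u$ for some $u\in\D^\times$. Since $ut\in M$, we have $utu^{-1}\in k\{\tau\}$.
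\end{proof}

\subsection{Concluding the classification}
\begin{proof}[Proof of Theorem~\ref{t:rings}]
By Corollary~\ref{c:dichotomy}, we may assume $D$ is split over $K$ and contains an element $t$ of degree $n>0$.

We first make $t$ central. If $s\in D$ has degree $0$, then $\lc(s)^{1/p^{ni}}=\lc(t^{-i}st^i)\in K$ for all $i$, so $\lc(s)$ lies in the finite field $\bigcap_iK^{p^i}$. So $D$ has finitely many leading coefficients in each degree, and its closure in $\Dh$ is a finite-dimensional left vector space over $\F_p((t^{-1}))$. As $D$ acts faithfully on this space by right multiplication, it satisfies a polynomial identity. By Kaplansky's theorem, $D$ is finite-dimensional over its centre. The powers of $t$ are thus dependent over the centre, which must therefore contain an element of positive degree. We take this element as $t$.

Now $D\subseteq\Cen(t)$, and by Lemma~\ref{l:cent} we may enlarge $K$ so that $\Cen(t)$ is split over $K$. Its centre $Z$ is a global function field, on which $-\deg$ defines a place $\infty$. By Riemann-Roch there is a non-constant $t'\in Z$ with no pole other than $\infty$. Then $\deg t'>0$, the field $\F_p(t')$ is split over $K$, and $\Cen(t)\subseteq\Cen(t')$. The centre $Z'$ of $\Cen(t')$ commutes with $t$ and with $\Cen(t)$, so $Z'\subseteq Z$. Hence $t'$ has only one pole in $Z'$, so $Z'\otimes_{\F_p(t')}\F_p((t'^{-1}))$ is a field, the completion at that pole. Therefore
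$$\Cen(t')\otimes_{\F_p(t')}\F_p((t'^{-1}))$$
is a simple ring, and multiplication embeds it in $\Dh$.

We deduce that $t'$ satisfies the hypothesis of Proposition~\ref{p:poly}. Otherwise, take a shortest non-trivial relation $\sum_i\xi_ic_i=0$ with $\xi_i\in\D$ and with $c_i\in\F_p((t'^{-1}))$ independent over $\F_p(t')$. We may assume $\xi_1=1$. Conjugating by $t'$ and subtracting gives a shorter relation, which must be trivial. So all $\xi_i$ lie in $\Cen(t')$, contradicting the previous paragraph.

Thus $\phi:=ut'u^{-1}\in k\{\tau\}$ for some $u$. It has positive degree and commutes with $uDu^{-1}$, so $uDu^{-1}\subseteq\End^0(\phi)$.
\end{proof}

\section{Elekes-Szabó and sum-product consequences}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Constant co-ordinates affect neither alternative, so we delete them. By Lemma~\ref{l:witness}, we must show that $V$ has a witness if and only if (ii) holds. That (ii) suffices follows from Proposition~\ref{p:construct} and Example~\ref{x:rational}(a)--(c).

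Conversely, suppose $V$ has a witness. By Proposition~\ref{p:special} and Lemma~\ref{l:witness}, we may assume $V=H_B\leq G^l$ with $\dim G=1$. If $G$ is $\Gm$ or an elliptic curve, it only remains to clear denominators in $B$.

Let $G=\Ga$. By column operations and a permutation of the rows, we may assume $B$ has $m$ columns and begins with the identity matrix. Join $i\leq m$ to $j>m$ when $b_{ji}\neq0$. The components of this graph decompose $H_B$ as a product, so we may assume it is connected. Applying $u_j\in\D^\times$ to the $j$-th co-ordinate, for each $j$, is a co-ordinatewise correspondence which replaces $b_{ji}$ by $u_jb_{ji}u_i^{-1}$. We use this to make the entries on a spanning tree equal to $1$, so that $B$ is normalised.

By Lemma~\ref{l:entries} and Theorem~\ref{t:rings}, some $uBu^{-1}$ has entries in $k$ or in some $\End^0(\phi)$. Now $H_B$ is in co-ordinatewise correspondence with $H_{uBu^{-1}}$. In the second case, multiplying by a non-zero element of $\F_p[\phi]$ brings the entries into $\End(\phi)$ without changing the group.
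\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:sumprod}]
If (i) fails, there is an internal $A\subseteq\ns{K_r}$ with $|A|$ infinite and $\delta(\sum_jf_j(A))=1$ at scale $|A|$. Then $f_1A\approx-f_jA$ for $j\geq2$, so $A\approx A$ and $A\approx-f_1^{-1}f_jA$. Lemma~\ref{l:ring} and Theorem~\ref{t:rings} give (ii).

If (ii) holds, the elements $s_j:=uf_1^{-1}f_ju^{-1}$ lie in a rational division ring for some $u$, say rational over $L$. Given $\eps>0$, apply Lemma~\ref{l:folner} to the $s_j$. The sets $X:=U^J\cdot g\subseteq L$, formed as in the proof of Proposition~\ref{p:construct}, are arbitrarily large and satisfy $|\sum_js_jX|=O(|X|^{1+\eps})$. Let $A:=u^{-1}X$. Then $|A|$ is comparable to $|X|$, and $A\subseteq K_r$ with $r$ independent of $\eps$ and $J$. As $\sum_jf_j(A)$ is covered by boundedly many translates of $f_1u^{-1}(\sum_js_jX)$, (i) fails.
\end{proof}

\begin{example}
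Let $K=\F_p(\theta)$. Conjugation in $\D$ preserves degree and $\tau$-adic order, and changes the leading coefficient of an element of degree $0$ only by a power of Frobenius. An element of degree $0$ commuting with a Drinfeld module has leading coefficient in a finite field.

So $\theta$ cannot be conjugated into any $\End^0(\phi)$, and $\tau$ cannot be conjugated into $k$. This proves the bound on $|A+\theta A+\tau(A)|$ from the introduction and, by Lemma~\ref{l:entries} and Theorem~\ref{t:rings}, the powersaving for \eqref{e:example}.

Similarly, $s=(\tau+1)^{-1}(\theta\tau+1)$ has degree $0$ and transcendental leading coefficient, while $s-1$ has $\tau$-adic order $1$. So $x^p+x+\theta y^p+y$ takes at least $c|A|^{1+\eps}$ values on $A\times A$ for every finite $A\subseteq K$. No such bound holds for $x+y^p+\theta y$, which comes from the Carlitz module $\phi=\tau+\theta$.
\end{example}

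\begin{question}
Our proofs give no explicit value of $\eps$. Can it be chosen independently of $r$? Also, for finitely generated $K$ and $d>1$, Propositions~\ref{p:special} and~\ref{p:construct} give a necessary condition and a sufficient condition for the absence of a powersaving, but we have not closed the gap between them. Must the division rings be rational, up to co-ordinatewise correspondence, as they are when $d=1$?
\end{question}

\end{document}
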